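\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbf P}
\newcommand{\NN}{\mathbf N}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cc}{\mathfrak c}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sA}{\mathsf A}
\newcommand{\sV}{\mathsf V}
\newcommand{\sC}{\mathsf C}
\newcommand{\bC}{\overline{\mathsf C}}
\newcommand{\Hb}{\mathrm{Hilb}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\SW}{\mathrm{SW}}
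\newcommand{\Div}{\mathrm{Div}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Res}{Res}

\title{Donaldson-Thomas theory of $S\times\PP^1$\\ and Seiberg-Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the relative Donaldson-Thomas theory of $S\times\PP^1$ for an arbitrary smooth
projective surface $S$. The rubber and cap operators on Fock space are given by an explicit
formula in the Seiberg-Witten invariants of $S$, and they determine all relative and descendent
invariants. Conversely, the theory determines the Seiberg-Witten invariants. When $b_1(S)=0$, the
same formula computes the big quantum cohomology of every Hilbert scheme of points on $S$. For any
projective threefold with a smooth divisor, it expresses the relative invariants in terms of the
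absolute ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a smooth connected complex projective surface with canonical class $K$, and let
$S^{[m]}$ be the Hilbert scheme of $m$ points on $S$. This paper concerns the Donaldson-Thomas
theory of
$$X=S\times\PP^1$$
with boundary conditions along fibers of the projection to $\PP^1$. The boundary conditions are
cohomology classes of $S^{[m]}$, and the invariants with three relative fibers deform the cup
product of $S^{[m]}$.

The equivariant analog of this theory was solved for $\CC^2$ by Okounkov and Pandharipande
\cite{OP}. Maulik and Oblomkov \cite{MO} treated the $A_n$ resolutions, where they evaluate the
divisor operators and deduce the rest from a nondegeneracy conjecture. In both cases the answer
agrees with the quantum cohomology of the Hilbert scheme. Both proofs rely on a torus action and a
holomorphic symplectic form, and a general surface has neither.

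We give a solution for every $S$. Apart from the cohomology ring of $S$ and the class $K$, its
only input is the Seiberg-Witten theory of $S$. All of this input is needed, since it can be read
back from the DT invariants. When $b_1(S)=0$, we deduce the big quantum cohomology of every
$S^{[m]}$. For such surfaces this answers Problem~1 of \cite{OPix}, which asks for the quantum
cohomology ring of the Hilbert schemes of a projective surface.

The solution is an explicit formula with finitely many terms in each degree. We do not sum the
series in closed form, and we do not address its rationality or the comparison with the
Gromov-Witten theory of $X$.

\subsection{Definitions}\label{definitions}

Cohomology has rational coefficients unless we say otherwise, and $H_2(S,\ZZ)$ is identified with
$H^2(S,\ZZ)$. We write
$$\FF=\bigoplus_{m\ge0}\FF_m,\qquad \FF_m=H^*(S^{[m]}),$$
for the Fock space of $S$, and $(a,b)$ for its Poincar\'e pairing.

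Let $D\subset X$ be a union of $n\ge 0$ fibers. The relative moduli space
$I_\chi(X/D,(\beta,m))$ parametrizes subschemes $Z$ of dimension at most $1$ in expansions of $X$
along $D$. Here $\chi=\chi(\OO_Z)$, and the class of $Z$ projects to $\beta$ on $S$ and has degree
$m$ over $\PP^1$. This space is proper, has a virtual class, and has boundary maps
$\epsilon_1,\dots,\epsilon_n$ to $S^{[m]}$; see \cite{MNOP,LW}. We call the pair $(\beta,k)$, with
$k=\chi-m$, the \emph{degree} of $Z$.

For $\xi\in H^*(X)$ and $l\ge0$, the descendent $\sigma_l(\xi)$ is the integral of
$\ch_{l+2}(\II)\,\xi$ over the fibers of the universal target, where $\II$ is the universal ideal
sheaf. Given a polynomial $f$ in descendents and classes $a_i\in\FF_m$, we set
$$\langle f\,|\,a_1,\dots,a_n\rangle^{\DT}_m=\sum_{\beta,\chi}q^{\chi-m}s^\beta
\int_{[I_\chi(X/D,(\beta,m))]^{vir}}f\,\prod_{i=1}^n\epsilon_i^*(a_i).$$
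We do not divide by the degree $0$ series. The DT product $\circ$ on $\FF_m$ is defined by
$$(a\circ b,c)=\langle 1\,|\,a,b,c\rangle^{\DT}_m.$$

Let $\Div_\beta$ be the Hilbert scheme of effective divisors of class $\beta$ on $S$. It has a
virtual class of dimension $d_\beta=\beta\cdot(\beta-K)/2$, constructed in \cite{DKO}. Choose a
basis $e_i$ of $H^1(S)$, and write the class of the universal divisor as
\begin{equation}\label{kunneth}
[\cD]=\beta\otimes1+\sum_i e_i\otimes\theta_i+1\otimes h\in H^2(S\times\Div_\beta).
\end{equation}
Let $\AAA$ be the free graded-commutative algebra on the symbols $\theta_i$ and $h$. The
\emph{Seiberg-Witten invariant} of $\beta$ is the functional
$$\SW_\beta:\AAA\to\QQ,\qquad \SW_\beta(f)=\int_{[\Div_\beta]^{vir}}f.$$
By \cite{DKO,CK}, it is the gauge-theoretic invariant of the canonical $\mathrm{spin}^c$ structure
twisted by $\beta$. When $p_g(S)=0$, the chamber is specified by the component of the positive
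cone which contains the ample classes.

The graded ring $H^*(S,\ZZ)$, its orientation, and the class $K$ form the \emph{classical data} of
$S$. An isomorphism $\varphi$ between the classical data of two surfaces induces an isomorphism of
the algebras $\AAA$. It also induces an isomorphism of Fock spaces, by relabelling the Nakajima
basis. We say that $\varphi$ \emph{identifies} two theories if it matches their invariants in every
degree.

\subsection{DT/SW correspondence}

Our first theorem is the evaluation of the theory.

\begin{theorem}\label{main solution}
For every surface $S$, each coefficient of $\langle f\,|\,a_1,\dots,a_n\rangle^{\DT}_m$ is given
by a finite universal formula in the classical data and the Seiberg-Witten invariants of $S$.
\end{theorem}

The formula is \eqref{solution}, with the cap operator evaluated by Theorem~\ref{operator theorem}.
No nondegeneracy assumption is needed, because descendents replace divisors as generators of the
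DT ring. The dependence on Seiberg-Witten theory can be reversed.

\begin{theorem}\label{main equivalence}
Let $\varphi$ be an isomorphism between the classical data of two surfaces $S$ and $S'$. Then
$\varphi$ identifies the relative descendent DT theories of $S\times\PP^1$ and $S'\times\PP^1$ if
and only if it identifies the Seiberg-Witten invariants of $S$ and $S'$.
\end{theorem}

We carry out the calculation for the bundle $\PP(N\oplus\OO)$, where $N$ is any line bundle on
$S$. This gives a statement about all threefolds.

\begin{theorem}\label{main pairs}
Let $Y$ be a smooth projective threefold and let $D\subset Y$ be a smooth divisor. Every relative
descendent DT invariant of $Y/D$ is an explicit finite linear combination of absolute descendent
invariants of $Y$. The coefficients are computed from the classical data and the Seiberg-Witten
invariants of the components of $D$, together with the maps on homology and cohomology induced by
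their inclusions in $Y$.
\end{theorem}

This is a sheaf-theoretic counterpart of a theorem of Maulik and Pandharipande \cite{MP}. Their
theorem takes the full Gromov-Witten theory of the divisor as input.

\subsection{Relation to quantum cohomology of $S^{[m]}$}

A genus $0$ stable map $C\to S^{[m]}$ determines a subscheme of $S\times C$, and hence a degree
$(\beta,k)$. We weight it by $q^ks^\beta$. In all statements about the Gromov-Witten theory of
$S^{[m]}$, the class $\beta$ is taken modulo torsion. Let $*_u$ denote the big quantum product at
the point $u$.

\begin{theorem}\label{main hilb}
Suppose $b_1(S)=0$. Each genus $0$ descendent Gromov-Witten invariant of $S^{[m]}$ is given by a
finite universal formula in the classical data and the Seiberg-Witten invariants of $S$. Moreover,
there are series $u_0$ and $\eta$ with values in $\FF_m$, given by formulas of the same kind, such
that $\eta$ is invertible and
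$$a\circ b=\eta*_{u_0}a*_{u_0}b.$$
\end{theorem}

The first assertion takes the form of a mirror formula, Theorem~\ref{mirror theorem}. The second
is the modified comparison of the two rings predicted in the last section of \cite{MO}. The
existence of such a comparison follows formally from the wall-crossing formula of Nesterov
\cite{Ne}, who evaluated the correction for stable pairs when $S$ is a del Pezzo surface. In that
case it is a change of Novikov variables. For minimal surfaces of general type we will see that
$u_0$ can have components of degree at least $4$, so the comparison takes place in big quantum
cohomology.

\begin{theorem}\label{main hilb equivalence}
Suppose $H_1(S,\ZZ)=0$, and let $\varphi$ be as in Theorem~\ref{main equivalence}. Then $\varphi$
identifies the small quantum cohomology of $S^{[m]}$ and $S'^{[m]}$ for all $m$ if and only if it
identifies the Seiberg-Witten invariants of $S$ and $S'$.
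\end{theorem}

For these surfaces, any one of three theories therefore determines the other two:
$$
\begin{array}{ccc}
 & \text{Seiberg-Witten theory of } S & \\[4pt]
 & \swarrow\!\!\!\!\nearrow\hspace{2.5cm}\nwarrow\!\!\!\!\searrow & \\[4pt]
\text{DT theory of } S\times\PP^1 & \longleftrightarrow &
\text{Quantum cohomology of all } S^{[m]}
\end{array}
$$

\begin{cor}\label{main corollary}
In each of the following cases, $\varphi$ identifies the DT theories of $S\times\PP^1$ and
$S'\times\PP^1$. If $b_1(S)=0$, it also identifies the genus $0$ Gromov-Witten theories of the
Hilbert schemes.
\begin{enumerate}
\item $\varphi$ is induced by an oriented diffeomorphism which preserves the canonical
$\mathrm{spin}^c$ structure and, if $p_g=0$, the ample component of the positive cone.
\item $S$ and $S'$ are minimal of general type, and $\varphi$ is any isomorphism of classical data.
\end{enumerate}
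\end{cor}

Earlier calculations for projective $S$ concern special surfaces or special curve classes. They
include $(\PP^2)^{[2]}$ \cite{Gr}, the classes with $\beta=0$ \cite{LL}, a vanishing theorem for
$p_g>0$ \cite{HLQ}, and the divisor operators for fiber classes of elliptic surfaces \cite{OPix}.
The reduced theory of a $K3$ surface \cite{Ob} uses a different virtual class and is not treated
here.

\subsection{Overview}

We use the torus action on $\PP^1$ in place of one on $S$. The invariant ideal sheaves are
parametrized by nested Hilbert schemes of points and curves on $S$. Gholampour and Thomas \cite{GT}
express the virtual classes of these schemes in terms of Seiberg-Witten classes, and this evaluates
the descendent vertex. The theory relative to one fiber is the product of the vertex and an unknown
rubber operator. The product is polynomial in the equivariant parameter, while the rubber operator
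is the identity plus a polar part. Since tautological classes generate $H^*(S^{[m]})$, these two
conditions determine both. We then show that the rubber operator, deformed by descendents, is the
fundamental solution of the big quantum connection. The converse statements come from the lowest
power of $q$ in each curve class.

Several of these ideas have earlier sources. Sheaf counts on local surfaces were related to
Seiberg-Witten invariants in \cite{Ko,GSY,GT,La}; there all curves are compact and no boundary
conditions appear. Oberdieck and Pandharipande \cite{ObP} apply localization on $S\times\PP^1$ and
a universality argument to $K3$ and abelian surfaces. The capping of a vertex, and the exchange of
relative conditions for descendents, come from \cite{OP,MO,MOOP,PP,Ok}. Our reconstruction is a
Birkhoff factorization in the sense of \cite{CG}, and the deformation by descendents is modelled on
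the big $I$-functions of \cite{CFK}.

The operator formula is stated in section~\ref{rubber theory} and proved in
sections~\ref{proof of operator theorem} and \ref{localization}. Section~\ref{preliminaries}
collects the results we quote. The mirror formula is proved in section~\ref{mirror}, the lowest
order terms are computed in section~\ref{leading}, and the theorems above are deduced in
section~\ref{main proofs}.

\section{Rubber theory of a surface}\label{rubber theory}

All the invariants above will be written in terms of two operators, the rubber and the cap. In this
section we define them and state their evaluation.

\subsection{Notation}\label{notation}

Fix a line bundle $N$ on $S$; we also write $N$ for its first Chern class. Let
$$\pi:P=\PP(N\oplus\OO)\to S$$
be the projective completion of $N$, with zero section $S_0$ and infinity section $S_\infty$. The
group $\CC^*$ scales the fibers. Let $\mathfrak t$ be its standard character and let
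$z=c_1(\mathfrak t)$. The equivariant normal bundle of $S_0$ is $\NN=N\otimes\mathfrak t$, and that
of $S_\infty$ is $\NN^{-1}$. For $K$-theory classes $E,F$ on $S\times T$, we write $\chi(E,F)$ for
the pushforward of $E^\vee\otimes F$ to $T$.

A \emph{series} is a sum $\sum c_{\beta,k}\,q^ks^\beta$, where $\beta$ runs over effective classes
(including $0$) and $k$ is bounded below for each $\beta$. It is \emph{small} if all its terms with
$\beta=0$ have $k>0$. For a series of operators on $\FF$, we require the coefficient of
$q^ks^\beta$ to map $\FF_m$ to $\FF_{m-N\cdot\beta}$, and the lower bound on $k$ may depend on $m$.
An effective class has only finitely many decompositions into nonzero effective classes. Hence, if
$\sA$ is small, a given coefficient of $\sA^j$ on $\FF_m$ receives no terms when $j\gg0$. In
particular, $1+\sA$ is invertible.

Let $\Gamma$ be a monoid of degrees in which $k$ is bounded below for each $\beta$, and in which
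$k\ge0$ when $\beta=0$. Each $\alpha\in\Gamma$ has finitely many summands. Let $R_\alpha$ be the
quotient of $\QQ[\Gamma]$ by the monomials whose degree is not a summand of $\alpha$. This is a
local Artin ring, and the ring of series supported on $\Gamma$ is the inverse limit of the
$R_\alpha$. Substitutions of small series into formal power series will be made in these rings.

\subsection{Fock space}\label{fock}

Let $\DD$ be the free graded-commutative algebra on symbols $\sigma_l(\gamma)$, $l\ge 0$, which are
linear in $\gamma\in H^*(S)$. A $K$-theory class $E$ on $S\times T$ defines a homomorphism
$$\DD\to H^*(T),\quad \tau\mapsto\tau(E),\qquad \sigma_l(\gamma)(E)=\int_S\ch_{l+2}(E)\,\gamma.$$
We write $I$ for the universal ideal sheaf on $S\times S^{[m]}$, and $\qq_j(\gamma)$ for the
Nakajima operators.

\begin{lemma}\label{classical}
The map $\DD\to\FF_m$, $\tau\mapsto\tau(I)$, is surjective. In the Nakajima basis, this map, the
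cup product, and the integral on $\FF_m$ are computed by universal rules from the classical data.
\end{lemma}

\begin{proof}
These are results of Lehn \cite{Le} and Li, Qin and Wang \cite{LQW}. Surjectivity is the main
theorem of \cite{LQW}. We recall the rules. Let $\mathfrak d$ be multiplication by
$c_1(\OO^{[m]})$, and let $\mathfrak G(\gamma)$ be multiplication by
$\int_S\ch(\OO/I)\,\mathrm{td}(S)\,\gamma$. By \cite[Theorem~3.10]{Le}, the commutators
$[[\mathfrak d,\qq_i(\gamma)],\qq_j(\gamma')]$ are expressed through the cup product of $S$ and
$K$. They determine $\mathfrak d$, since $\FF$ is irreducible. The operator $\mathfrak G(\gamma)$
kills the vacuum, commutes with $\mathfrak d$, and satisfies
$$[\mathfrak G(\gamma),\qq_1(\gamma')]=\exp(\mathrm{ad}\,\mathfrak d)\,\qq_1(\gamma\gamma').$$
This determines it, because $\mathfrak d$ and the $\qq_1(\gamma')$ generate $\FF$ from the vacuum.
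Finally, the unit and the point class of $S^{[m]}$ are obtained from the vacuum by applying
$\qq_1(1)^m/m!$ and $\qq_1(\mathrm{pt})^m$.
\end{proof}

We fix a linear map $\lambda:\FF\to\DD$, preserving cohomological degree, such that
$$\lambda(a)(I)=a\quad\text{on }S^{[m]}\text{ for every }a\in\FF_m.$$

\subsection{Rubber geometry}\label{rubber geometry}

Let $Z$ be a subscheme of dimension at most $1$ in $P$, or in a chain of copies of $P$. If $Z$
projects to the class $\beta$ and $Z\cdot S_0=m$, then $Z\cdot S_\infty=m-N\cdot\beta$. We define
the degree of $Z$ to be $(\beta,k)$, where
$$k=\chi(\OO_Z)-Z\cdot S_\infty.$$
Degrees add when subschemes are glued. Let $I_m(\beta,k)$ be the moduli space of such subschemes
of $P$ relative to $S_\infty$, with boundary map $\epsilon$. Let $I_m(\beta,k)^\sim$ be the rubber
space, which is relative to both sections and is taken modulo scaling. It has boundary maps
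$\epsilon_0,\epsilon_\infty$ and a cotangent line class $\psi_0$ at $S_0$.

We allow two kinds of \emph{bulk class} on these spaces.
\begin{enumerate}
\item For any $N$, the descendent $\kappa=\sigma_l(\pi^*\gamma)$ of a class $\gamma\in H^*(S)$.
\item For $N=\OO$, the universal target is the product of $S$ with a family of curves $\mathcal C$.
Given $G\in\DD$, we take $\kappa$ to be the integral of $G(\II)\in H^*(\mathcal C)$ over the fibers
of $\mathcal C$.
\end{enumerate}
When the target breaks into two parts, a bulk class is the sum of the bulk classes of the parts.
Fix finitely many bulk classes $\kappa_i$, and formal variables $x_i$ of the same parities. We
write $x\kappa=\sum x_i\kappa_i$ and use the usual sign rule.

The \emph{rubber operator} is defined on $a\in\FF_m$ by
$$\Psi(a)=a+\sum_{\beta,k}q^ks^\beta\,\epsilon_{\infty*}\left(
\frac{e^{x\kappa}\,\epsilon_0^*(a)}{-z-\psi_0}\cap[I_m(\beta,k)^\sim]^{vir}\right).$$
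We define $\Theta$ by
$$\Psi=1-\Theta/z+O(z^{-2}).$$
For $N=\OO$ and $x=0$, the part of $\Theta$ with $\beta\neq0$ is the analog of the operator
$\Theta^{\DT}$ of \cite{MO}. The \emph{cap} is defined on $\tau\in\DD$ by the equivariant
pushforward
$$\sC_m(\tau)=\sum_{\beta,k}q^ks^\beta\,\epsilon_*\left(e^{x\kappa}\,\tau(\II|_{S_0})
\cap[I_m(\beta,k)]^{vir}\right),$$
where the restriction is derived. The moduli spaces are proper, so the coefficients of
$\sC_m(\tau)$ are polynomials in $z$. We write $\bC_m$ for the specialization to $z=0$.

\subsection{The vertex}\label{vertex section}

A \emph{chain} is a sequence
$$\cc=(n_0,\dots,n_\ell;\ \beta_1,\dots,\beta_\ell),\qquad \ell\ge0,$$
of nonnegative integers and effective classes. We require $n_{j-1}\ge n_j$ whenever $\beta_j=0$,
with strict inequality if $j=\ell$. Put $\beta_{>j}=\beta_{j+1}+\dots+\beta_\ell$ and
\begin{gather*}
\beta(\cc)=\sum_{j}j\beta_j,\qquad m(\cc)=n_\ell+N\cdot\beta(\cc),\\
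k(\cc)=\sum_{j=0}^{\ell}\Big(n_j-n_\ell-\tfrac12\,\beta_{>j}\cdot(\beta_{>j}+K)
-j\,N\cdot\beta_{>j}\Big).
\end{gather*}
Consider the product
$$W_\cc=\prod_{j=0}^\ell S^{[n_j]}\times\prod_{j=1}^\ell\Div_{\beta_j},$$
with the product virtual class and the projection $\epsilon:W_\cc\to S^{[n_\ell]}$. On
$S\times W_\cc$ there are universal ideals $I_j$ and universal divisors $\cD_j$. Define
$$J_j=I_j(-\cD_{j+1}-\dots-\cD_\ell),\qquad F_j=J_j-J_{j-1},\qquad
E_\cc=\sum_{j=0}^\ell F_j\,\NN^{-j},$$
where $J_{-1}=0$. On $W_\cc$, define
\begin{align*}
\CO_j&=\chi(\OO,\OO(\cD_j))-\chi(I_{j-1},I_j(\cD_j)),\\
\Norm_\cc&=\sum_{0\le i<j\le\ell}\Big(\chi\big(F_i,(J_\ell-J_j)\,\NN^{i-j}\big)
-\chi\big(F_j,J_i\,\NN^{j-i}\big)\Big).
\end{align*}
Every weight of $\Norm_\cc$ is nonzero, so its Euler class is invertible once $z$ is inverted. For
the two kinds of bulk class we set, respectively,
\begin{equation}\label{bulk}
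\kappa(\cc)=\int_S\frac{\ch_{l+2}(E_\cc)-\ch_{l+2}(I_\ell)}{z+N}\,\gamma,\qquad
\kappa(\cc)=\frac{G(E_\cc)-G(I_\ell)}{z}.
\end{equation}
The \emph{vertex} is the series
\begin{equation}\label{vertex}
\sV_m(\tau)=\sum_{m(\cc)=m}q^{k(\cc)}s^{\beta(\cc)}\,
\epsilon_*\left(\frac{e^{x\kappa(\cc)}\,\tau(E_\cc)}{e(\Norm_\cc)}
\prod_{j=1}^\ell c_{n_{j-1}+n_j}(\CO_j)\cap[W_\cc]^{vir}\right).
\end{equation}

\begin{lemma}\label{vertex lemma}
Each coefficient of \eqref{vertex} is a finite sum, and $\sV_m(\tau)-\tau(I)$ is a small series.
The term of a chain $\cc$ is obtained by applying
$\SW_{\beta_1}\otimes\dots\otimes\SW_{\beta_\ell}$ to an element of
$$\FF_{n_\ell}\otimes\AAA^{\otimes\ell}[z^{\pm1}][[x]]$$
which is computed by universal rules from the classical data and $c_1(N)$.
\end{lemma}

\begin{proof}
Fix $m(\cc)$ and $\beta(\cc)$. This fixes $n_\ell$ and leaves finitely many choices for the nonzero
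$\beta_j$ and their positions. The summands of $k(\cc)$ with $\beta_{>j}\ne0$ are then bounded
below. Each remaining summand with $j<\ell$ equals $n_j-n_\ell$, which is positive. So $k(\cc)$ is
bounded below and takes each value finitely often. If $\beta(\cc)=0$, then $k(\cc)>0$ except for
$\cc=(m)$, whose term is $\tau(I)$.

By Grothendieck-Riemann-Roch, the integrand is a universal expression in the K\"unneth components
of the classes $\ch(I_j)$ and $[\cD_j]$. The first are handled by Lemma~\ref{classical}. By
\eqref{kunneth}, integration of the second over $[\Div_{\beta_j}]^{vir}$ is the functional
$\SW_{\beta_j}$. Only finitely many cohomological degrees contribute.
\end{proof}

\subsection{Operator formula}

Let $\sV\lambda$ be the operator on $\FF$ which acts on $\FF_m$ by $\sV_m\circ\lambda$, and define
$\sC\lambda$ and $\bC\lambda$ in the same way. By Lemma~\ref{vertex lemma}, the operator
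$$\sA=\sV\lambda-1$$
is small. Let $[\ \cdot\ ]_-$ denote the part of a series with negative powers of $z$.

\begin{theorem}\label{operator theorem}
For every surface $S$ and every line bundle $N$,
\begin{gather*}
\Psi=1-[\sA]_-+\big[[\sA]_-\sA\big]_--\Big[\big[[\sA]_-\sA\big]_-\sA\Big]_-+\cdots,\\
\sC_m(\tau)=\Psi\,\sV_m(\tau).
\end{gather*}
\end{theorem}

In each degree the sum is finite. The theorem shows that $\Psi-1$ and $\sC\lambda-1$ are small, so
$\sC\lambda$ has an inverse whose coefficients are polynomial in $z$.

\section{Geometric preliminaries}\label{preliminaries}

We use three geometric results from the literature, and record them here in the form we need.

\subsection{Results from \cite{GT}}

For a chain $\cc$, the \emph{nested Hilbert scheme} $\cN_\cc\subset W_\cc$ is the closed subscheme
which represents the conditions
$$I_{j-1}(-\cD_j)\subset I_j,\qquad j=1,\dots,\ell.$$
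The following is proved in \cite[Section~5]{GT}; see in particular Theorem~5.6 there. The virtual
class was first constructed in \cite{GSY}.

\begin{theorem}\label{GT theorem}
For any smooth projective surface $S$, the scheme $\cN_\cc$ has a perfect obstruction theory whose
virtual tangent bundle has class
\begin{equation}\label{GT tangent}
\chi(\OO,\OO)-\sum_{j=0}^\ell\chi(J_j,J_j)+\sum_{j=1}^\ell\chi(J_{j-1},J_j).
\end{equation}
The pushforward of its virtual class to $W_\cc$ is
$\prod_{j=1}^\ell c_{n_{j-1}+n_j}(\CO_j)\cap[W_\cc]^{vir}$.
\end{theorem}

\subsection{Degeneration to the normal cone}\label{normal cone}

Suppose $\iota:S\hookrightarrow Y$ is a divisor with normal bundle $N$ in a smooth projective
threefold. Fix descendents $\sigma_{l_i}(\xi_i)$ of classes $\xi_i\in H^*(Y)$, write
$x\sigma=\sum x_i\sigma_{l_i}(\xi_i)$, and take the bulk classes
$$\kappa_i=\sigma_{l_i}(\pi^*\iota^*\xi_i).$$
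For $\tau\in\DD$ and $a\in\FF_m$, we define
\begin{align*}
\mathsf Z_m(Y\,|\,\tau)&=\sum_{\chi,\ B\cdot S=m}q^\chi v^B
\int_{[I_\chi(Y,B)]^{vir}}e^{x\sigma}\,\tau(\II|_S),\\
\mathsf Z(Y/S\,|\,a)&=\sum_{\chi,\ B\cdot S=m}q^\chi v^B
\int_{[I_\chi(Y/S,B)]^{vir}}e^{x\sigma}\,\epsilon^*(a),
\end{align*}
where $B\in H_2(Y,\ZZ)$. Since $\sigma_l(\gamma)(\II|_S)=\sigma_l(\iota_*\gamma)$, the first series
consists of absolute descendent invariants. We extend both linearly to series, with $s^\beta$
acting as $v^{\iota_*\beta}$.

\begin{lemma}\label{degeneration}
We have
$$\mathsf Z_m(Y\,|\,\tau)=\mathsf Z\big(Y/S\,|\,\bC_m(\tau)\big).$$
The same holds if both sides are taken relative to a further smooth divisor, disjoint from $S$ and
with fixed boundary conditions.
\end{lemma}

\begin{proof}
Blow up $S\times0$ in $Y\times\CC$. The central fiber is the union of $Y$ and $P$ along
$S=S_\infty$. The proper transform of $S\times\CC$ meets it in $S_0$, away from the singular locus.
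Hence $\tau(\II|_S)$ extends over the family and specializes to $\tau(\II|_{S_0})$. The pullback of
$\xi_i$ restricts to $\xi_i$ on $Y$ and to $\pi^*\iota^*\xi_i$ on $P$, so $e^{x\sigma}$ specializes
to $e^{x\sigma}e^{x\kappa}$. A subscheme of $Y$ with invariants $(B',\chi')$, glued to a subscheme
of $P$ of degree $(\beta,k)$, has invariants $(B'+\iota_*\beta,\chi'+k)$. The claim is now the
degeneration formula of Li and Wu \cite{LW}.
\end{proof}

\subsection{Results from \cite{Ne}}\label{nesterov section}

Here we assume $b_1(S)=0$ and $N=\OO$, and we fix $m$. For $n\ge2$, let $Q_n(\beta,k)$ be the space
of $n$-pointed genus $0$ stable quasimaps to $S^{[m]}$ constructed in \cite{Ne}. It parametrizes a
prestable curve $C$ without rational tails and a subscheme $Z\subset S\times C$ of dimension at
most $1$ and degree $(\beta,k)$. The subscheme must be flat of length $m$ near the nodes and
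markings, and the pair must have finitely many automorphisms. Thus $Q_2$ is the rubber space, with
$\psi_1=\psi_0$, and $Q_3$ is the moduli space of $X$ relative to three fibers. These spaces are
proper. Their virtual classes are those of DT theory, and they split along the boundary by the
degeneration formula.

We write $\langle\ \cdot\ \rangle^Q$ and $\langle\ \cdot\ \rangle^{\Hb}$ for the genus $0$
quasimap and Gromov-Witten invariants of $S^{[m]}$, summed over degrees with weight $q^ks^\beta$.
Unstable terms are omitted. The following is the genus $0$ case of the wall-crossing formula of
\cite{Ne}.

\begin{theorem}\label{nesterov}
There is a small series $\mu(z)$ with coefficients in $\FF_m[z]$ such that, for $n\ge2$,
$$\langle a_1\psi^{l_1},\dots,a_n\psi^{l_n}\rangle^Q=\sum_{j\ge0}\frac1{j!}
\langle a_1\psi^{l_1},\dots,a_n\psi^{l_n},
\underbrace{\mu(-\psi),\dots,\mu(-\psi)}_{j}\rangle^{\Hb}.$$
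\end{theorem}

We will not need the value of $\mu$. All the series here are supported on the monoid generated by
the degrees of subschemes of $X$ of degree $m$ over $\PP^1$. This monoid satisfies the conditions
of section~\ref{notation}.

\section{Proof of Theorem \ref{operator theorem}}\label{proof of operator theorem}

The theorem follows from three statements about the $\CC^*$-action on $I_m(\beta,k)$, together with
the polynomiality of the cap.

\subsection{List of propositions}

The first two statements concern the fixed points whose target is not expanded.

\begin{prop}\label{fixed loci}
The part of the fixed locus of $I_m(\beta,k)$ with target $P$ is isomorphic to the disjoint union
of the schemes $\cN_\cc$ with $(m(\cc),\beta(\cc),k(\cc))=(m,\beta,k)$. On $P\times\cN_\cc$, the
universal ideal sheaf has equivariant class
\begin{equation}\label{ideal class}
\II=\sum_{j=0}^\ell\pi^*F_j\otimes\OO(-jS_0).
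\end{equation}
\end{prop}

\begin{prop}\label{virtual class}
The virtual class induced on the fixed locus $\cN_\cc$ is the class of Theorem~\ref{GT theorem}.
The virtual normal bundle is the restriction of $\Norm_\cc$.
\end{prop}

The third adds the contribution of expanded targets.

\begin{prop}\label{factorization}
For all $\tau\in\DD$, we have $\sC_m(\tau)=\Psi\,\sV_m(\tau)$.
\end{prop}

\subsection{Reconstruction}

Granting these propositions, we prove Theorem~\ref{operator theorem}.

\begin{proof}
The second formula is Proposition~\ref{factorization}. It gives
$$\sC\lambda=\Psi(1+\sA).$$
The left side is polynomial in $z$, and $\Psi-1$ contains only negative powers of $z$. Taking polar
parts, we find
$$\Psi=1-[\Psi\sA]_-.$$
Substitute this equation into itself repeatedly. After $j$ steps we obtain the first $j$ terms of
the stated sum, and a remainder which contains $\Psi$ and $j$ factors of $\sA$. Since $\sA$ is
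small, any given coefficient of the remainder vanishes on $\FF_m$ for $j\gg0$.
\end{proof}

\section{Localization}\label{localization}

\subsection{Proof of Proposition \ref{fixed loci}}

Let $T$ be a connected scheme of finite type with trivial action. Let
$\II\subset\OO_{P\times T}$ be the ideal of an invariant flat family of subschemes of dimension at
most $1$, transverse to $S_\infty$. On the chart
$$P\smallsetminus S_\infty=\mathrm{Spec}_S\bigoplus_{j\ge0}\NN^{-j},$$
the ideal is graded. It therefore has the form $\bigoplus J_j\otimes\NN^{-j}$ for a sequence of
ideals
$$J_0\subset J_1\subset\dots\subset J_\ell=J_{\ell+1}=\dots\subset\OO_{S\times T}.$$
We take $\ell$ minimal. Flatness of $\OO/\II$ on this chart means that every $\OO/J_j$ is flat over
$T$.

The other chart gives a second sequence of ideals. Transversality to $S_\infty$ says that its
inclusions are equalities on each fiber, and hence equalities by flatness and Nakayama's lemma. So
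$\II=\pi^*J_\ell$ away from $S_0$. The bound on the dimension says that $J_\ell$ has finite
colength on each fiber, and that $J_0$ is nonzero on each fiber.

Each $J_j$ is then a flat family of torsion-free sheaves of rank $1$. Its double dual $L_j$ is a
line bundle, and $J_j=I_j\otimes L_j$ for a flat family $I_j$ of ideals of points
(\cite[Lemma~6.13]{Kol}; see also the proof of \cite[Theorem~2.7]{PT}). We have $L_\ell=\OO$. The
inclusions induce maps $L_{j-1}\to L_j$ which are nonzero on every fiber. Their zero schemes are
flat families of divisors $\cD_j$, and $I_{j-1}(-\cD_j)\subset I_j$. This defines a map
$T\to\cN_\cc$ for a unique chain $\cc$. Conversely, a map $T\to\cN_\cc$ gives sheaves $J_j$ as in
section~\ref{vertex section}. They are flat and inject into $\OO$ on each fiber, so the quotients
are flat. The two constructions are inverse to each other.

The quotient $\pi^*J_\ell/\II$ has a filtration whose graded pieces are the sheaves
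$(J_\ell/J_j)\otimes\NN^{-j}$ on $S_0$. Adding their classes and Euler characteristics gives the
formulas for $\beta(\cc)$ and $k(\cc)$. It also gives
$$\II=\pi^*J_\ell-\sum_{j<\ell}\pi^*(J_\ell-J_j)\otimes\big(\OO(-jS_0)-\OO(-(j+1)S_0)\big),$$
which is \eqref{ideal class} after summation by parts. \qed

\subsection{Proof of Proposition \ref{virtual class}}

Where the target is $P$, the virtual tangent bundle is $\chi_P(\OO,\OO)-\chi_P(\II,\II)$, with
$\chi_P$ the pairing along $P$. The restriction sequence for $S_0$ shows that
$$R\pi_*\OO(dS_0)=\begin{cases}
1+\NN+\dots+\NN^d,&d\ge0,\\
-(\NN^{-1}+\dots+\NN^{d+1}),&d<0,\end{cases}$$
where the second sum is empty for $d=-1$. By \eqref{ideal class}, the virtual tangent bundle
restricts on $\cN_\cc$ to
$$\chi(\OO,\OO)-\sum_{i,j}\chi\big(F_i,\,F_j\otimes R\pi_*\OO((i-j)S_0)\big).$$
We collect the powers of $\NN$, using $F_0+\dots+F_j=J_j$. For $w>0$, the parts of weight $w$ and
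$-w$ are
$$-\sum_{i\ge w}\chi(F_i,J_{i-w}\,\NN^{w})\qquad\text{and}\qquad
\sum_{i\le\ell-w}\chi\big(F_i,(J_\ell-J_{i+w})\,\NN^{-w}\big).$$
Their sum over $w$ is $\Norm_\cc$. The part of weight $0$ is
$$\chi(\OO,\OO)-\sum_i\chi(F_i,J_i),$$
which equals \eqref{GT tangent}. By Siebert's formula \cite[Theorem~4.6]{Si}, the virtual class of
a projective scheme depends only on the scheme and the $K$-theory class of the virtual tangent
bundle. So the two virtual classes on $\cN_\cc$ agree. \qed

\subsection{Proof of Proposition \ref{factorization}}

We apply virtual localization \cite{GP} in its relative form \cite{GV,MNOP,OP}. By
\eqref{ideal class}, the restrictions of $\II$ to $S_0$ and $S_\infty$ are $E_\cc$ and $I_\ell$. So
the insertion $\tau(\II|_{S_0})$ restricts to $\tau(E_\cc)$ on $\cN_\cc$. Localization along the
fibers of the target shows that a bulk class restricts to the class $\kappa(\cc)$ of \eqref{bulk}.
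These classes and $\Norm_\cc$ are all pulled back from $W_\cc$. By
Proposition~\ref{virtual class}, Theorem~\ref{GT theorem} and the projection formula, the fixed
points with target $P$ contribute $\sV_m(\tau)$.

Any other fixed point consists of an invariant subscheme of $P$, transverse to $S_\infty$, glued to
an arbitrary stable subscheme of the remaining components of the target. These points form the
fiber products
$$\cN_\cc\times_{S^{[n_\ell]}}I_{n_\ell}(\beta',k')^\sim.$$
The virtual class is the pullback along the diagonal of the product of the two virtual classes. The
virtual normal bundle is the sum of $\Norm_\cc$ and the line which smooths the target along
$S_\infty$, whose Euler class is $-z-\psi_0$. The action on the rubber components is trivial, and
both degrees and bulk classes are additive. These loci therefore contribute
$(\Psi-1)\,\sV_m(\tau)$. \qed

\section{Mirror formula}\label{mirror}

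In this section we assume $b_1(S)=0$ and $N=\OO$, and we fix $m$. Choose a homogeneous basis $a_i$
of $\FF_m$, and let $\kappa_i$ be the bulk class of the second kind attached to $G_i=\lambda(a_i)$.
We regard $x=\sum x_ia_i$ as a point of $\FF_m$, acting on $\FF_m$ by cup product. We write
$\Psi(x)$ and $\Theta(x)$ to display the dependence on $x$.

For $\mathbf t\in\FF_m[\psi]$, define an operator $\Phi(\mathbf t)$ by
$$(\Phi(\mathbf t)a,b)=(a,b)+\sum_{n\ge0}\frac1{n!}
\Big\langle\frac{a}{-z-\psi},b,\underbrace{\mathbf t,\dots,\mathbf t}_n\Big\rangle^{\Hb},$$
and write $\Phi=1-\Theta^{\Hb}/z+O(z^{-2})$. For $u\in\FF_m$, the operator $\Phi(u)$ is the
fundamental solution of the big quantum connection. The derivative of $\Theta^{\Hb}(u)$ in the
direction $a$ is $a*_u$, and the string equation gives
\begin{equation}\label{string}
\Theta^{\Hb}(u)\,1=u.
\end{equation}

\begin{theorem}\label{mirror theorem}
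We have
$$\Phi(u)=\Psi(x)\,e^{-x/z},\qquad\text{where}\qquad u=x+\Theta(x)\,1.$$
\end{theorem}

The change of variables is invertible, since $\Theta(x)$ is small. For the proof, we place the
rubber operator and the quasimap invariants in a single family. For $t=\sum t_ia_i$, define
$\Psi(t,x)$ by the same formula as $\Phi(t)$, using the spaces $Q_{n+2}$ and the additional
insertion $e^{x\kappa}$. Define $\Theta(t,x)$ from it as before. Then $\Psi(0,x)=\Psi(x)$, and
Theorem~\ref{nesterov} says that
\begin{equation}\label{wall crossing}
\Psi(t,0)=\Phi(t+\mu(-\psi)).
\end{equation}

\subsection{Differential equations}

Let $U=1-A/z+O(z^{-2})$ be an operator on $\FF_m$ depending on formal parameters. We call $U$
\emph{horizontal} if
$$-z\,dU=dA\cdot U,$$
where $d$ is the differential in the parameters.

\begin{lemma}\label{horizontal}
The operator $\Psi(t,x)e^{-x/z}$ is horizontal in $(t,x)$. The operator $\Phi(\mathbf t)$ is
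horizontal in the coefficients of $\mathbf t$.
\end{lemma}

\begin{proof}
Consider the universal curve over the stack of pointed prestable curves of genus $0$, with sections
$p_1,p_2,\dots$. Each node which separates $p_1$ from $p_2$ cuts the fiber into two parts. Let
$\Delta$ be the divisor swept out by the parts containing $p_2$, with one branch for each such
node. The divisor $p_2-p_1+\Delta$ has degree $0$ on every component of every fiber, so it is
pulled back from the base. Restricting to $p_1$ identifies it:
\begin{equation}\label{psi relation}
\psi_1=[p_2]-[p_1]+[\Delta].
\end{equation}

Write $\Psi(t,x)=1+\sum_{l\ge0}(-z)^{-l-1}\Psi_l$, so that $\Psi_0=\Theta$. The restriction of
\eqref{psi relation} to $p_3$ says that $\psi_1$ is the boundary divisor separating $p_1$ from
$p_2$ and $p_3$. The virtual class splits along this divisor, and $e^{x\kappa}$ is the product of
the corresponding classes on the two sides. Hence
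$$\partial_{t_i}\Psi_{l+1}=\partial_{t_i}\Theta\cdot\Psi_l.$$
The same argument applies to stable maps, with any power of $\psi$ at $p_3$. This proves the claim
for $\Phi$.

Next, multiply \eqref{psi relation} by $G_i(\II)$ and integrate over the fibers of the universal
curve. The left side becomes $\psi_1\kappa_i$. The sections contribute
$\epsilon_2^*(a_i)-\epsilon_1^*(a_i)$. The divisor $\Delta$ contributes the boundary divisor
separating $p_1$ from $p_2$, with $\kappa_i$ inserted on the side of $p_2$. Hence
$$\partial_{x_i}\Psi_{l+1}=a_i\Psi_l-\Psi_la_i+\partial_{x_i}\Theta\cdot\Psi_l.$$
Summing both identities over $l$ gives
$$-z\,d\Psi=(d\Theta+dx)\,\Psi-\Psi\,dx.$$
So $\Psi e^{-x/z}$ is horizontal, with $A=\Theta+x$.
\end{proof}

The next lemma is a form of the constitutive relations of Dijkgraaf and Witten \cite{DW}.

\begin{lemma}\label{rigidity}
Let $R$ be a local Artin $\QQ$-algebra, and let $U(t,y)$ be horizontal over $R[[t,y]]$, where
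$t\in\FF_m$. Suppose that $A(t,0)\,1\equiv t$ modulo the maximal ideal of $R$. Then
$$U(t,y)=U(t',0)$$
for some $t'\in\FF_m\otimes R[[t,y]]$ with coordinates in the maximal ideal.
\end{lemma}

\begin{proof}
Applying $d$ to the equation of horizontality gives $dA\wedge dA=0$. So the partial derivatives of
$A$ commute, in any system of coordinates. By hypothesis, we may take
$u=\sum u_ia_i=A(t,y)\,1$ and $y$ as coordinates. In these coordinates
$$(\partial_{u_i}A)\,1=a_i,\qquad(\partial_{y_j}A)\,1=0.$$
Therefore
$$(\partial_{y_j}A)\,a_i=(\partial_{y_j}A)(\partial_{u_i}A)\,1
=(\partial_{u_i}A)(\partial_{y_j}A)\,1=0.$$
It follows that $\partial_{y_j}A=0$, and then that $\partial_{y_j}U=0$. Thus $U$ depends only on
$u$, and we take $t'$ to be the solution of $A(t',0)\,1=A(t,y)\,1$.
\end{proof}

\subsection{Proof of Theorem \ref{mirror theorem}}

It suffices to work over one of the Artin rings $R_\alpha$, where $\mu$ is a polynomial with
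nilpotent coefficients. Both operators of Lemma~\ref{horizontal} satisfy the hypothesis of
Lemma~\ref{rigidity}, by \eqref{string} and \eqref{wall crossing}. For $\Phi$, we take $t$ to be
the constant term of $\mathbf t$ and $y$ to be its other coefficients.

Apply Lemma~\ref{rigidity} to $\Psi(t,x)e^{-x/z}$, then use \eqref{wall crossing}, and then apply
Lemma~\ref{rigidity} to $\Phi$. This gives
$$\Psi(t,x)e^{-x/z}=\Psi(t',0)=\Phi(t'+\mu(-\psi))=\Phi(u)$$
for some series $u$ with values in $\FF_m$. To find $u$, apply the coefficient of $-1/z$ on each
side to $1$ and use \eqref{string}. The result is
\begin{equation}\label{two parameter}
\Psi(t,x)e^{-x/z}=\Phi(u),\qquad u=x+\Theta(t,x)\,1.
\end{equation}
The theorem is the case $t=0$. \qed

\section{Leading terms}\label{leading}

We now locate the Seiberg-Witten invariants inside the rubber operator. In this section $N=\OO$.
The operators $\Theta$ and $\Theta^{\Hb}$ are taken at $x=0$ and $u=0$ unless an argument is
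displayed.

Let $M\subset H^2(S,\ZZ)$ be the monoid generated by the classes with $\SW_\beta\ne0$. Its elements
are effective. We write $\beta'<\beta$ if $\beta-\beta'$ is a nonzero element of $M$. By
Lemma~\ref{vertex lemma}, we may restrict the sum \eqref{vertex} to chains with all $\beta_j\in M$.
By Theorems~\ref{operator theorem} and \ref{mirror theorem}, only classes in $M$ occur in $\Psi$
and $\Phi$.

We compare the theory of $S$ with a second theory, denoted by primes, of one of two kinds.
\begin{enumerate}
\item The theory of a surface $S'$ whose classical data are identified with those of $S$, and for
which $M'=M$. We use the same map $\lambda$ for both.
\item The specialization of the theory of $S$ to $s=0$. Here we put $\SW'_0=\SW_0$, and
$\SW'_\beta=0$ for $\beta\neq0$.
\end{enumerate}
In both cases $\sV'$ is given by \eqref{vertex} with $\SW'$ in place of $\SW$, the cap $\sC'$ is
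polynomial in $z$, and Theorems~\ref{operator theorem} and \ref{mirror theorem} apply. We write
$\delta$ for the difference between an unprimed and a primed quantity.

\subsection{Minimal chains}

Suppose $\beta\in M$ satisfies
\begin{equation}\label{minimality}
\delta\SW_\beta\ne0,\qquad \delta\SW_{\beta'}=0\ \text{ for all }\beta'\in M\text{ with }
\beta'<\beta.
\end{equation}
Then $\beta\ne0$, since $\Div_0$ is a point with its usual fundamental class. Define $g$ by
$2g-2=\beta\cdot(\beta+K)$. For fixed $m$, put
$$k_0=1-g-m,\qquad\alpha=(\beta,k_0),\qquad r=m+1-g.$$
The chain $(0,m;\beta)$ has degree $\alpha$, and the classes attached to it are
\begin{gather*}
E=\OO(-\cD)+\big(I-\OO(-\cD)\big)\,\mathfrak t^{-1},\qquad
\CO=\chi\big(\OO,(\OO/I)(\cD)\big),\\
\Norm=\big(\chi(\OO,\OO)-\chi(I,\OO(-\cD))\big)\otimes\mathfrak t.
\end{gather*}
The last class has rank $r$, so
\begin{equation}\label{euler}
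1/e(\Norm)=z^{-r}\big(1+O(1/z)\big).
\end{equation}
We regard all the characteristic classes here as having coefficients in $\FF_m\otimes\AAA$. A
subscript $\alpha$ denotes the coefficient of $q^{k_0}s^\beta$, and $\Res$ denotes the coefficient
of $1/z$.

\begin{lemma}\label{residue lemma}
For all $m\ge0$ and all $\tau\in\DD$,
$$\delta\Theta_\alpha\big(\tau(I)\big)=
\Res\ \delta\SW_\beta\left(\frac{\tau(E)\,c_m(\CO)}{e(\Norm)}\right).$$
\end{lemma}

\begin{proof}
Say that a degree $(\beta',k')$ is \emph{below} $\alpha$ if $\beta'<\beta$, or if $\beta'=\beta$
and $k'<k_0$. Consider a chain with $\beta(\cc)\le\beta$ which contributes to $\delta\sV_m$. By
\eqref{minimality}, some $\beta_j$ equals $\beta$. Since $\beta(\cc)=\sum j\beta_j$, we must have
$\beta_1=\beta$, and the other $\beta_j$ vanish. For such a chain
$$k(\cc)=k_0+n_0+\sum_{j\ge1}(n_j-m)\ge k_0,$$
with equality only for $\cc=(0,m;\beta)$. So $\delta\sV_m$ vanishes below $\alpha$, and only this
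chain contributes in degree $\alpha$.

In a product of small series, a term of degree below $\alpha$ involves only factors of degree below
$\alpha$. The same is true for a term of degree $\alpha$ with at least two factors. By
Theorem~\ref{operator theorem}, it follows that $\delta\Psi$ vanishes below $\alpha$, for any bulk
classes. It also follows that
$$\delta\sC_m(\tau)_\alpha=\delta\Psi_\alpha\big(\tau(I)\big)+\delta\sV_m(\tau)_\alpha.$$
The left side is polynomial in $z$. Taking the residue gives the lemma.
\end{proof}

As a check, take $S=\PP^2$, $m=1$ and $\beta=H$ the class of a line, and compare with $s=0$. Then
$r=2$, $c_1(\CO)=H+h$, and $\SW_H$ extracts the coefficient of $h^2$. For
$\tau=-\sigma_0(\mathrm{pt})$ we have $\tau(I)=H^2$ and $\tau(E)=H^2+zh$. The lemma gives
$\Theta_\alpha(H^2)=\SW_H(h(H+h))=1$, the number of lines through two points.

\subsection{Nonvanishing}

Let $L$ be a line bundle on $S$ of class $\beta$. Setting $\theta_i=h=0$ specializes $c(\CO)$ to
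the Chern class of the tautological bundle $L^{[m]}$. By \cite[Theorem~4.6]{Le}, the part of
$c(L^{[m]})$ which involves only the operators $\qq_1$ is $\qq_1(1+\beta)^m/m!$ applied to the
vacuum. A nonzero effective class is not torsion, so
\begin{equation}\label{lehn}
c_j(L^{[m]})\ne0\qquad\text{for }0\le j\le m.
\end{equation}

\begin{prop}\label{nonvanishing}
Assume \eqref{minimality}, and take $m$ large enough that $r\ge2d_\beta+2$. Then
$\delta\Theta_\alpha\ne0$ on $\FF_m$. If $H_1(S,\ZZ)=0$, then
$\delta\Theta^{\Hb}_\alpha=\delta\Theta_\alpha$ on $\FF_m$.
\end{prop}

\begin{proof}
Suppose $\delta\Theta_\alpha=0$. Let $\mathbb B$ be the algebra generated by $\FF_m$ and the
classes $\tau(E)$. By Lemma~\ref{residue lemma},
\begin{equation}\label{vanishing}
\Res\ \delta\SW_\beta\left(\frac{f\,c_m(\CO)}{e(\Norm)}\right)=0\qquad\text{for all }
f\in\mathbb B.
\end{equation}
Direct calculation gives
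$$\ch_2(E)=\ch_2(I)-z[\cD].$$
Integrate this against classes in $H^2(S)$, $H^3(S)$ and $H^4(S)$. Since $\beta$ is not torsion,
\eqref{kunneth} shows that $\mathbb B$ contains $z$, $z\theta_i$ and $zh$.

The functional $\delta\SW_\beta$ is nonzero and is supported in degree $2d_\beta$. Choose a
monomial $f_0\in\AAA$ of this degree on which it does not vanish. The monomial has at most
$2d_\beta\le r-1$ factors, so $z^{r-1}f_0\in\mathbb B$. By \eqref{euler}, equation
\eqref{vanishing} for this element reads
$$\delta\SW_\beta(f_0)\cdot c_m(L^{[m]})=0.$$
This contradicts \eqref{lehn}.

For the second claim, take the bulk classes of section~\ref{mirror}. Theorem~\ref{mirror theorem}
gives
\begin{equation}\label{first order mirror}
\Theta(x)+x=\Theta^{\Hb}\big(x+\Theta(x)\,1\big)
\end{equation}
in both theories. We work over $R_\alpha$, for the monoid generated by the degrees of the chains
with $m(\cc)=m$ and all $\beta_j\in M$. Proper summands of $\alpha$ are below $\alpha$, so
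$\delta\Theta(x)$ is a multiple of $q^{k_0}s^\beta$. By \eqref{first order mirror}, the same holds
for $\delta\Theta^{\Hb}(u)$. This monomial is annihilated by the maximal ideal of $R_\alpha$.
Modulo that ideal, $\Theta(x)$ vanishes and $\Theta^{\Hb}(u)$ is cup product with $u$. Subtracting
the two copies of \eqref{first order mirror} at $x=0$, we obtain
$$\delta\Theta_\alpha=\delta\Theta^{\Hb}_\alpha+\big(\delta\Theta_\alpha(1)\big)\cup.$$
Since $r\ge2$, Lemma~\ref{residue lemma} and \eqref{euler} give $\delta\Theta_\alpha(1)=0$.
\end{proof}

\section{Proofs of Main Theorems}\label{main proofs}

\subsection{Inverting the cap}

We first prove Theorem~\ref{main pairs}, in the notation of section~\ref{normal cone}. The operator
$\bC\lambda$ is invertible. Given $a\in\FF$, let $b_m$ be the component in $\FF_m$ of
$(\bC\lambda)^{-1}a$. Lemma~\ref{degeneration} gives
\begin{equation}\label{relative absolute}
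\mathsf Z(Y/S\,|\,a)=\sum_m\mathsf Z_m\big(Y\,|\,\lambda(b_m)\big).
\end{equation}
The series $b_m$ are computed by Theorem~\ref{operator theorem} and Lemma~\ref{vertex lemma}.
Only finitely many terms contribute to each coefficient of \eqref{relative absolute}, because the
classes involved are effective and the powers of $q$ are bounded below in each class. If $D$ has
several components, we remove them one at a time. This proves Theorem~\ref{main pairs}.

Now take $Y=X$ and $N=\OO$. All the operators preserve $\FF_m$, so we fix $m$ and omit it from
$\sV$ and $\sC$. For $a\in\FF_m$, set
$$\widehat a=\lambda\,(\bC\lambda)^{-1}a,\qquad\text{so that}\qquad\bC(\widehat a)=a.$$
The descendents of $X$ are generated by the classes $\sigma_l(\gamma\otimes1)$ and
$\sigma_l(\gamma\otimes\mathrm{pt})$. The former are bulk classes. The latter are the generators of
$\DD$, evaluated along any fiber outside $D$.

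\begin{prop}\label{solution prop}
For bulk classes of the first kind, $\tau\in\DD$, and $n\ge0$,
\begin{equation}\label{solution}
\langle e^{x\kappa}\,\tau\,|\,a_1,\dots,a_n\rangle^{\DT}_m=
\big(\bC(\tau\,\widehat a_1\cdots\widehat a_n),\ \bC(1)\big).
\end{equation}
At $x=0$, the map $\bC$ is a surjective homomorphism from $\DD$, with scalars extended to series,
onto the DT ring:
$$\bC(\tau\tau')=\bC(\tau)\circ\bC(\tau').$$
\end{prop}

\begin{proof}
By Lemma~\ref{degeneration}, a relative fiber with boundary condition $\bC(\tau')$ may be exchanged
for the insertion $\tau'$. Exchange each $a_i=\bC(\widehat a_i)$ for $\widehat a_i$. Then exchange
the insertion $1$ for a relative fiber at $\infty$ with boundary condition $\bC(1)$. The result is
the right side of \eqref{solution}, by the definition of the cap. In the same way,
$$\langle1\,|\,\bC(\tau),\bC(\tau'),c\rangle^{\DT}_m=\langle\tau\tau'\,|\,c\rangle^{\DT}_m
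=(\bC(\tau\tau'),c).$$
\end{proof}

Theorem~\ref{main solution} follows from \eqref{solution}, Theorem~\ref{operator theorem} and
Lemma~\ref{vertex lemma}.

\subsection{Divisor operators}

As in \cite{MO}, the divisor operators are derivatives of $\Theta$. We set $x=0$. For
$\omega\in H^2(S)$, let $G_\omega=-\sigma_0(\omega)$, and let $\partial_\omega$ be the derivation
with $\partial_\omega s^\beta=(\omega\cdot\beta)s^\beta$.

\begin{lemma}\label{divisor}
For $a,b\in\FF_m$,
$$\langle G_\omega\,|\,a,b\rangle^{\DT}_m=\big(G_\omega(I)\cup a+(\partial_\omega\Theta)\,a,\ b\big).$$
\end{lemma}

\begin{proof}
For any chain, $\ch_2(E_\cc)=\ch_2(I_\ell)-z\sum_j j[\cD_j]$. Hence
$$\sV(G_\omega\tau)=\big(G_\omega(I)+z\partial_\omega\big)\sV(\tau).$$
Applying $\Psi$ gives $\sC(G_\omega\tau)=(\mathsf M+z\partial_\omega)\,\sC(\tau)$, where
$$\mathsf M=\Psi\,G_\omega(I)\,\Psi^{-1}-z(\partial_\omega\Psi)\Psi^{-1}
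=G_\omega(I)+\partial_\omega\Theta+O(1/z).$$
The cap and the inverse of $\sC\lambda$ are polynomial in $z$, so $\mathsf M$ is too. The term
$O(1/z)$ therefore vanishes. Setting $z=0$, we find $\bC(G_\omega\widehat a)=\mathsf Ma$. By
Lemma~\ref{degeneration}, the left side of the lemma is $(\bC(G_\omega\widehat a),b)$.
\end{proof}

\subsection{Proofs of Theorems \ref{main equivalence}, \ref{main hilb} and
\ref{main hilb equivalence}}

We begin with Theorem~\ref{main hilb}.

\begin{proof}
Theorems~\ref{operator theorem} and \ref{mirror theorem} compute $\Theta^{\Hb}(u)$, whose
coefficients are the primary invariants with at least two insertions. The remaining genus $0$
invariants follow from the divisor equation and the topological recursion relations \cite{KM}. This
step is also universal, because the divisors $G_\omega(I)$ and $c_1(\OO^{[m]})$ have degrees
$\omega\cdot\beta$ and $k$ on a curve of degree $(\beta,k)$.

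Setting $x=0$ in \eqref{two parameter} gives
$$\Theta(t,0)=\Theta^{\Hb}\big(\Theta(t,0)\,1\big).$$
The derivative of $\Theta(t,0)$ at $t=0$ in the direction $a$ is the operator $a\,\circ$. Put
$$u_0=\Theta(0,0)\,1,\qquad\eta=1\circ1.$$
Differentiation yields $a\circ b=(a\circ1)*_{u_0}b$. In particular,
$a\circ1=1\circ a=\eta*_{u_0}a$, and the formula for $\circ$ follows. The series $\eta$ is
invertible because $\eta-1$ is small.
\end{proof}

We prove Theorems~\ref{main equivalence} and \ref{main hilb equivalence} together.

\begin{proof}
If $\varphi$ identifies the Seiberg-Witten invariants, it identifies the other two theories by
Theorems~\ref{main solution} and \ref{main hilb}.

Conversely, suppose $\varphi$ identifies the DT theories. By Lemma~\ref{divisor}, it matches the
coefficients of $\Theta$ with $\beta\ne0$. We claim that $M$ is generated by the classes which
occur in $\Theta$. These classes lie in $M$. On the other hand, $M$ is generated by its
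indecomposable elements, since it consists of effective classes. An indecomposable element
satisfies \eqref{minimality} for the comparison with $s=0$, so it occurs in $\Theta$ by
Proposition~\ref{nonvanishing}. This proves the claim. The same holds for $S'$, and so
$\varphi(M)=M'$.

We may now compare $S$ with $S'$ as in section~\ref{leading}. If the Seiberg-Witten invariants
differ, choose a class $\beta\in M$ at which they differ and which has least degree with respect to
a polarization of $S$. It satisfies \eqref{minimality}. Proposition~\ref{nonvanishing} then gives
$\delta\Theta_\alpha\ne0$, a contradiction.

Finally, suppose $H_1(S,\ZZ)=0$ and $\varphi$ identifies the small quantum products. By the divisor
equation, it matches the coefficients of $\Theta^{\Hb}$ with $\beta\ne0$. The same argument
applies, using the second part of Proposition~\ref{nonvanishing}.
\end{proof}

\subsection{Topological invariance}

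We now prove Corollary~\ref{main corollary}. In each case it is enough to show that $\varphi$
identifies the Seiberg-Witten invariants.

\begin{proof}
In the first case, the gauge-theoretic invariants agree up to one overall sign, which comes from
the homology orientation. The sign is $+1$, because $\SW_0(1)=1$ on both surfaces.

In the second case, note that $p_g$ and $\chi(\OO_S)$ are determined by the classical data. If
$p_g>0$, the only nonzero invariants are $\SW_0(1)=1$ and $\SW_K(1)=(-1)^{\chi(\OO_S)}$, by
\cite{DKO,CK}.

If $p_g=0$, then $b_1=0$ and each class $\beta$ comes from a unique line bundle $L$. If $L$ is
effective, then $H^2(L)=0$, and $\Div_\beta$ is the linear system $|L|$ with obstruction bundle
$H^1(L)\otimes\OO(1)$. So $\SW_\beta(h^{d_\beta})=1$ if $\beta$ is effective and $d_\beta\ge0$, and
$\SW_\beta=0$ otherwise.

Suppose $d_\beta\ge0$. By Riemann-Roch and $p_g=0$, exactly one of $\beta$ and $K-\beta$ is
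effective. We have $(2\beta-K)^2\ge K^2>0$. By the Hodge index theorem, either
$K\cdot\beta\le0$ or $K\cdot(K-\beta)\le0$, and equality forces the class in question to be
torsion. Since $K$ is nef, $\beta$ is effective exactly when $\beta=0$, or when $K\cdot\beta>0$ and
$\beta\ne K$. This condition involves only the classical data.
\end{proof}

We end by showing that $u_0$ need not lie in $H^0\oplus H^2$. Let $S$ be minimal of general type
with $b_1=0$. Choose a nonzero class $\beta$ with $\SW_\beta\ne0$, of least degree with respect to
a polarization. By the description above, $K\cdot\beta>0$. Take $m=g$, so that $r=1$, and apply
Lemma~\ref{residue lemma} to the comparison with $s=0$. We obtain
$$\Theta_\alpha(1)=\SW_\beta\big(c_m(\CO)\big)=\SW_\beta(h^{d_\beta})\cdot
c_{1+K\cdot\beta}(L^{[m]}),$$
because $g-d_\beta=1+K\cdot\beta$. This class is nonzero by \eqref{lehn}. A class which differs
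from $\beta$ by torsion contributes either the same term or zero, so there is no cancellation when
we pass to classes modulo torsion. Hence $u_0$ has a nonzero component in
$H^{2+2K\cdot\beta}(S^{[g]})$, and it cannot be absorbed into the Novikov variables by the divisor
equation.

\end{document}
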